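\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

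\begin{document}

\title{Einstein metrics on non-spin five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every closed simply connected five-manifold with torsion-free second homology carries an Einstein metric of positive scalar curvature. The new cases are the non-spin manifolds with $b_2\geq 2$. We also obtain infinitely many non-spin examples with torsion. The metrics come from an adiabatic construction whose limiting geometry is Sasaki--Einstein.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

We begin by recalling what is known about Einstein metrics in dimension five, and then state our results.

\subsection{Previous work}

A basic open question asks whether every closed manifold of dimension at least five has an Einstein metric \cite{Bes}. Simply connected five-manifolds are the first test, because Smale \cite{Sm} and Barden \cite{Ba} classified them: such a manifold $M$ is determined by the group $H_2(M;\bZ)$ together with the homomorphism $w_2:H_2(M;\bZ)\to\bZ/2$. Write $S^2\tilde\times S^3$ for the non-trivial $S^3$-bundle over $S^2$. If $H_2(M;\bZ)\cong\bZ^b$, then $M$ is $S^5$ for $b=0$, and for $b\geq1$ it is one of
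\begin{equation}\label{eq:list}
\#\,b\,(S^2\times S^3)\quad\text{(spin)},\qquad
(S^2\tilde\times S^3)\,\#\,(b-1)(S^2\times S^3)\quad\text{(non-spin)}.
\end{equation}

Most known Einstein metrics on simply connected five-manifolds are Sasakian. This source of examples goes back to Kobayashi's circle bundles over K\"ahler--Einstein manifolds \cite{Kob}, and was developed extensively by Boyer, Galicki, Koll\'ar and Nakamaye; see \cite{BG,Ko1}. All the spin manifolds in \eqref{eq:list} have Sasaki--Einstein metrics, the list being completed by Koll\'ar \cite{Ko2}. They even have toric ones, by work of Futaki--Ono--Wang \cite{FOW} and Cho--Futaki--Ono \cite{CFO}. But a simply connected Sasaki--Einstein manifold is spin, so this theory does not reach the second family in \eqref{eq:list}.

The other constructions reduce the Einstein equation to algebraic or ordinary differential equations. They give the metrics of Wang--Ziller on circle bundles over $S^2\times S^2$ \cite{WZ}, those of B\"ohm on $S^5$ and $S^2\times S^3$ \cite{Bo}, and those of Hashimoto--Sakaguchi--Yasui on both $S^3$-bundles over $S^2$ \cite{HSY}; see also \cite{CLPP,Ch} and the survey \cite{Wa}. All these manifolds have $b_2\leq1$. To the best of our knowledge, only two closed simply connected non-spin five-manifolds were known to be Einstein, namely $S^2\tilde\times S^3$ and the symmetric space $SU(3)/SO(3)$.

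Our method has an analogue in K\"ahler geometry. Building on Hong \cite{Ho} and Fine \cite{Fi}, Br\"onnle \cite{Br} produced extremal metrics on projectivised split bundles in \emph{adiabatic} classes. Such a class is the sum of a fixed class and a large multiple of a class in which the equation has already been solved. He works equivariantly for a torus, lets the equation depend on parameters in its Lie algebra, and applies the implicit function theorem.

\subsection{Introduction to the main problem}\label{sec:main}

We consider adiabatic Euler classes instead of K\"ahler classes. Let $X$ be a K\"ahler--Einstein del Pezzo surface, let $e\in H^2(X;\bZ)$, and consider the circle bundle with Euler class
\[
e+k\,c_1(X),\qquad k\gg0 .
\]
If its fibres have a suitable length of order $k^{-1}$, it is locally $O(k^{-1})$-close to Kobayashi's Sasaki--Einstein metric. The class $e$ is almost invisible in the local geometry, but it changes $w_2$. The task is to correct this approximate solution, and to do so in enough generality to reach every Betti number. This leads to our main result.

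\begin{theorem}\label{thm:main}
Every closed simply connected smooth five-manifold $M$ with torsion-free $H_2(M;\bZ)$ admits an Einstein metric of positive scalar curvature. If $M$ is not $S^5$, it admits a sequence of metrics $g_i$ with $\Ric(g_i)=4g_i$, uniformly bounded sectional curvature, and $\vol(g_i)\to0$. Each $g_i$ is invariant under an effective action of a three-torus.
\end{theorem}

Since the volume is locally constant on the moduli space of metrics with $\Ric=4g$ \cite[12.52]{Bes}, this moduli space has infinitely many components for each manifold in \eqref{eq:list}.

The general construction takes place in the following setting.
\begin{itemize}
\item[$(\ast)$] A compact Lie group $G$ acts on a closed connected manifold $Z$. We are given a central torus $\bT\subset G$ and a subtorus $K\subset\bT$ which acts freely. The quotient $S=Z/K$ is five-dimensional and has a $G$-invariant Sasaki--Einstein structure, whose Reeb flow is induced by a one-parameter subgroup of $G$.
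\end{itemize}
Let $\fk\subset\ft$ be the Lie algebras of $K\subset\bT$. Let $\cD(S)$ be the space of infinitesimal deformations of the transverse complex structure of $S$ (Definition~\ref{def:D}).

\begin{theorem}\label{thm:adiabatic}
Assume $(\ast)$ and $\cD(S)^G=0$. Then $\fk$ has a neighbourhood $\mathcal U$ in the Grassmannian of $\ft$ with the following property. If a subtorus $K'\subset\bT$ acts freely on $Z$ and its Lie algebra lies in $\mathcal U$, then $Z/K'$ carries a $G$-invariant metric with $\Ric=4g$. These metrics have uniformly bounded sectional curvature, and their volumes tend to zero along any sequence of distinct subtori $K'$.
\end{theorem}

The central point is that in dimension five there is no obstruction apart from $\cD(S)$; see Proposition~\ref{prop:kernel}. We give two further applications. The first extends the Wang--Ziller metrics to bases which are not products, and the second allows torsion.

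\begin{theorem}\label{thm:further}
\
\begin{enumerate}
\item[(i)] Let $X$ be the del Pezzo surface of degree $5$ or $6$ and let $e\in H^2(X;\bZ)$. For $k\gg0$ the circle bundle over $X$ with Euler class $e+k\,c_1(X)$ admits an Einstein metric of positive scalar curvature.
\item[(ii)] For $b\in\{1,2,3\}$ and every sufficiently large $m$, there is a closed simply connected non-spin Einstein five-manifold of positive scalar curvature with $H_2\cong\bZ^b\oplus(\bZ/m)^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Several ingredients have precedents. Obtaining closed manifolds at rational values of the parameters in a family of local Einstein metrics is familiar from the explicit solutions in \cite{GMSW,HSY,CLPP}. Comparing different quotients of one torus bundle is a standard device in the theory of collapse \cite{PT}. The relation between complex and Einstein deformations is due to Koiso \cite{Koi}; see \cite{vC} for the Sasakian case. Proposition~\ref{prop:kernel} was suggested by the Kaluza--Klein spectra computed in \cite{CDDF,EST}, although our proof does not use them.
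\end{remark}

\section{Preliminaries and background material}

This section fixes conventions and prepares the models to which Theorem~\ref{thm:adiabatic} will be applied.

\subsection{Background on Sasaki--Einstein five-manifolds}\label{sec:SE}

Let $S$ be a closed connected Sasaki--Einstein five-manifold with Reeb field $\xi$ and contact form $\eta$. Its metric is $g_0=\gamma+\eta^2$, where $(\gamma,J,\omega)$ is a K\"ahler structure on the local leaf spaces of $\xi$, and
\[
\omega=\gamma(J\cdot,\cdot),\qquad d\eta=2\omega,\qquad \Ric(\gamma)=6\gamma,\qquad \Ric(g_0)=4g_0 .
\]
A tensor is \emph{basic} if it comes from the local leaf spaces, and operators on basic tensors are those of $\gamma$. We write $\Delta\geq0$ for the Hodge Laplacian, $\Delta_L$ for the Lichnerowicz Laplacian, $\delta$ for minus the divergence, and $\delta^*$ for the symmetrised covariant derivative of a one-form.

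The Reeb field need not generate a circle action. Nevertheless integration by parts over $S$, Hodge theory and the spectral theorem hold for basic tensors as on a closed K\"ahler surface \cite{EK,BG}. We shall use three standard facts.

\begin{enumerate}
\item[(F1)] A real basic two-form splits as $\varphi=p\,\omega+\varphi'+\varphi^-$, where $\varphi'$ has type $(2,0)+(0,2)$ and $\varphi^-$ is primitive of type $(1,1)$. Its self-dual part is $\varphi^+=p\,\omega+\varphi'$. The operator $\Delta$ respects this splitting, and $\Delta\varphi'=\nabla^*\nabla\varphi'+12\varphi'$. No non-zero $\varphi'$ is parallel, since $\Ric(\gamma)\neq0$. Hence $\Delta$ and $\Delta-12$ are injective on forms of type $(2,0)+(0,2)$, and every closed self-dual basic form is a constant multiple of $\omega$. If $\varphi=d\alpha$ with $\alpha$ basic, then Stokes' theorem gives $\int_Sp=0$ and $\|\varphi^+\|_{L^2}=\|\varphi^-\|_{L^2}$.

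\item[(F2)] A basic symmetric two-tensor splits as $h=h_H+h_A$, with $h_H$ Hermitian and $h_A(J\cdot,J\cdot)=-h_A$. The operator $\Delta_L$ respects this splitting. Under $h_H\mapsto\psi=h_H(J\cdot,\cdot)$ it becomes $\Delta$ on $(1,1)$-forms. If $h_A$ is regarded as a $(0,1)$-form with values in $T^{1,0}$, then $\Delta_L-12$ becomes a positive multiple of the $\bar\partial$-Laplacian; see \cite{Koi} and \cite[12.92, 12.93]{Bes}. If $\psi$ is closed, then $\delta h_H+\frac12d\tr h_H=0$.

\item[(F3)] If $f$ is basic and $\Delta f=12f$, then $\nabla^2f$ is Hermitian, by Matsushima's Bochner argument. The form $\chi=\nabla^2f(J\cdot,\cdot)$ is closed, and $\chi^+=\frac14(\tr\nabla^2f)\,\omega=-3f\omega$.
\end{enumerate}

\begin{definition}\label{def:D}
$\cD(S)$ is the space of $\bar\partial$-harmonic basic $(0,1)$-forms with values in the transverse holomorphic tangent bundle.
\end{definition}

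If $\xi$ generates a circle action with quotient orbifold $\cX$, then $\cD(S)\cong H^1(\cX,T_\cX)$.

\subsection{Preparatory material}

\subsubsection{Five-manifolds with an action of a three-torus}

Fix $N\geq4$ and read indices modulo $N$. Let $\Pi$ be an $N$-gon which is the intersection of $\bR^N_{\geq0}$ with an affine plane, and whose $j$-th edge is cut out by the vanishing of the $j$-th coordinate. Put
\begin{equation}\label{eq:Z}
Z=\{z\in\bC^N:\ (|z_1|^2,\dots,|z_N|^2)\in\Pi\}.
\end{equation}
This is the moment-angle manifold of $\Pi$. It is closed, $2$-connected and of dimension $N+2$, and it is cut out transversally by $N-2$ equations invariant under the standard torus $T^N$ \cite{BP}. Each isotropy group lies in the coordinate two-torus of some pair $j,j+1$.

Call $w=(w_1,\dots,w_N)$ \emph{admissible} if the vectors $w_j$ generate a lattice $\Lambda$ of rank three and each pair $w_j,w_{j+1}$ extends to a basis of $\Lambda$. The surjection $\bZ^N\to\Lambda$ defined by $w$ induces a map from $T^N$ to a three-torus. Its kernel $K_w$ is a subtorus of dimension $N-3$ which acts freely on $Z$. The five-manifold $M_w=Z/K_w$ carries an effective action of $T^N/K_w$.

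\begin{lemma}\label{lem:top}
$M_w$ is simply connected and $H_2(M_w;\bZ)\cong\bZ^{N-3}$. It is spin if and only if some homomorphism $\Lambda\to\bZ/2$ takes the value $1$ on every $w_j$.
\end{lemma}

\begin{proof}
As $Z$ is $2$-connected, $M_w$ is simply connected and
\[
H_2(M_w;\bZ)=\pi_2(M_w)=\pi_1(K_w)=\ker(\bZ^N\to\Lambda).
\]
The normal bundle of $Z$ in $\bC^N$ is equivariantly trivial. So $TM_w$ is stably the sum of the $N$ complex line bundles associated with the coordinate characters of $K_w$. Therefore $w_2(a)=\sum_ja_j$ modulo $2$, for $a\in\ker(\bZ^N\to\Lambda)$. This vanishes identically exactly when the homomorphism $a\mapsto\sum_ja_j$ from $\bZ^N$ to $\bZ/2$ factors through $\Lambda$.
\end{proof}

\begin{lemma}\label{lem:dense}
The Lie algebras of the tori $K_w$, with $w$ admissible and $M_w$ non-spin, are dense in the Grassmannian of $(N-3)$-planes in $\bR^N$. The same holds with ``spin'' in place of ``non-spin''.
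\end{lemma}

\begin{proof}
We first prescribe residues modulo $2$. Let $e_1,e_2,e_3$ be the standard basis of $(\bZ/2)^3$. Put $\rho_1=e_1$ and $\rho_2=e_2$, and let $\rho_4,\rho_5,\dots,\rho_N$ be alternately $e_3$ and $e_2$. Put $\rho_3=e_1+e_2$ in the non-spin case and $\rho_3=e_1$ in the spin case. The $\rho_j$ span, and cyclically consecutive ones are independent. A linear form equal to $1$ on all of them exists in the spin case only.

Fix a non-empty open subset of the Grassmannian. The real $3\times N$ matrices of rank three with kernel in this subset form an open set, which is invariant under rescaling each row. Write the columns as $w_j=(x_j,y_j,t_j)$. Choose in this open set a product of open intervals on which all $x_j$ and all $D_j=x_jy_{j+1}-x_{j+1}y_j$ are non-zero. After dilating the intervals of one row by a large factor, we can choose the entries of that row to be integers satisfying any given congruences. We do this for the three rows in turn, each with its own factor, always requiring $w_j\equiv\rho_j$ modulo $2$.

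The $x_j$ are subject to no further condition. We then take $y_j\equiv1$ modulo each odd prime dividing $x_j$. Thus $(x_j,y_j)$ is non-zero modulo every odd prime, and the non-zero integers $D_j$ are now fixed.

Let $p$ be an odd prime dividing $\prod_jD_j$. Choose the residues of $t_1,\dots,t_N$ modulo $p$ successively, so that consecutive columns are independent modulo $p$. Each neighbouring column which has already been chosen excludes at most one value of $t_j$, so a choice is possible because $p\geq3$. The Chinese remainder theorem combines these finitely many conditions.

Consecutive columns are now independent modulo every prime. They therefore span a direct summand of $\bZ^3$, and hence of the lattice $\Lambda$ generated by all the columns. So $w$ is admissible. The index of $\Lambda$ in $\bZ^3$ is odd, so $\Lambda/2\Lambda=(\bZ/2)^3$, and Lemma~\ref{lem:top} shows that $M_w$ is spin or non-spin as required.
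\end{proof}

\subsubsection{The toric models}

We use the following two published results. For every $b\geq1$, the manifold $S=\#\,b\,(S^2\times S^3)$ has a toric Sasaki--Einstein structure \cite{CFO}. This means that the structure is invariant under an effective action of $T^3$ whose Lie algebra contains $\xi$. By the classification of toric contact manifolds \cite{Le}, such an $S$ is equivariantly diffeomorphic to $M_\nu$, where $\Pi$ is a cross-section of its moment cone and $\nu$ is the admissible tuple of primitive normals of that cone. Lemma~\ref{lem:top} gives $N=b+3$.

The next lemma is a form of the usual rigidity of toric varieties. We prove it because $\xi$ may be irregular.

\begin{lemma}\label{lem:toric}
For a toric Sasaki--Einstein five-manifold, $\cD(S)^{T^3}=0$.
\end{lemma}

\begin{proof}
The cone over $S$, without its apex, is a smooth toric variety covered by charts $\bC^2\times\bC^*$. The slices $\bC^2\times\{c\}$ are transverse to the complexified Reeb flow. They give transverse holomorphic coordinates $z_1,z_2$ in which $\mathrm{Lie}(T^3)/\bR\xi$ acts by the rotations of the two coordinates. A basis of this quotient defines global transversally holomorphic fields $Y_1,Y_2$. In each chart these are related to $z_1\partial_{z_1},z_2\partial_{z_2}$ by a constant invertible matrix.

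Let $\mu=\sum_i\mu^i\otimes\partial_{z_i}$ belong to $\cD(S)^{T^3}$. By invariance, each coefficient of the $(0,1)$-form $\mu^i$ has weight $1$ or $2$ under rotation of $z_i$. It is therefore $z_i$ times a smooth function. Hence $\mu=\kappa^1\otimes Y_1+\kappa^2\otimes Y_2$ with smooth basic $(0,1)$-forms $\kappa^a$. The fields $Y_a$ are independent on a dense set, so the $\kappa^a$ are globally defined and $\bar\partial$-closed.

Since $\Ric(\gamma)>0$, there are no non-zero harmonic basic one-forms. Thus $\kappa^a=\bar\partial f^a$ for basic functions $f^a$, and $\mu=\bar\partial(f^1Y_1+f^2Y_2)$. Being both harmonic and exact, $\mu$ vanishes.
\end{proof}

\subsubsection{The models with torsion}\label{sec:torsion}

Consider the smooth plane cubic $x^2y+y^2z+z^2x=0$. It is preserved by the automorphism $\tau=\mathrm{diag}(1,e^{2\pi i/3},e^{4\pi i/3})$ of $\bP^2$, and it contains the three fixed points of $\tau$. Let $X$ be the blow-up of $b\in\{1,2,3\}$ of these points, and let $C$ be the strict transform of the cubic. Then $X$ is a del Pezzo surface, $C$ is a smooth anticanonical curve, and $\tau$ acts on the pair $(X,C)$. Let $\cX$ be the orbifold with underlying surface $X$ and isotropy $\bZ/m$ along $C$.

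Berman \cite{Be} proved that, for a smooth anticanonical divisor in a Fano manifold and all sufficiently large $m$, this orbifold has a unique K\"ahler--Einstein metric with given positive Einstein constant. By uniqueness it is $\tau$-invariant.

\begin{lemma}\label{lem:cubic}
The automorphism $\tau$ fixes no non-zero element of $H^1(\cX,T_\cX)$.
\end{lemma}

\begin{proof}
The group in question is $H^1(X,T_X(-\log C))$, and there is an equivariant exact sequence
\[
0\to T_X(-C)\to T_X(-\log C)\to T_C\to0 .
\]
Let $\Omega$ be a meromorphic two-form on $X$ with divisor $-C$. Its residue spans $H^0(C,K_C)$. As $\tau|_C$ has order three and has a fixed point, $\tau^*\Omega=\zeta\Omega$ for a primitive cube root of unity $\zeta$.

Contraction with $\Omega$ identifies $T_X(-C)$ with $\Omega^1_X$, and $\tau$ acts trivially on $H^1(X,\Omega_X^1)=H^2(X;\bC)$. So $\tau$ acts by $\zeta^{-1}$ on $H^1(X,T_X(-C))$. It acts by $\zeta^{-2}$ on $H^1(C,T_C)=H^0(C,K_C^2)^*$. Neither group has non-zero invariants.
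\end{proof}

\subsection{Future extensions}

We do not settle the existence question for all simply connected five-manifolds. Our examples have circle actions without fixed points, and such actions restrict both the torsion and $w_2$ \cite{Ko3}. It would be interesting to remove the hypothesis $\cD(S)^G=0$ from Theorem~\ref{thm:adiabatic}. This would require solving an additional finite-dimensional equation on $\cD(S)^G$, which we do not study here.

\section{The formal solutions}

Throughout this section we assume $(\ast)$. We first transfer the Einstein equation from the varying manifolds $Z/K'$ to the fixed manifold $S$, where $g_0$ is an approximate solution. We then show that the linearised equation has no essential kernel.

\subsection{The first order approximate solution}\label{sec:twist}

Choose a splitting $\ft=\fk\oplus\mathfrak m$. The subspaces near $\fk$ are the graphs
\[
\fk_A=\{a+Aa:\ a\in\fk\},\qquad A\in\Hom(\fk,\mathfrak m).
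\]
Let $\cH\subset TZ$ be the horizontal distribution of a $G$-invariant connection on the principal $K$-bundle $\pi:Z\to S$. For small $A$, the algebra $\fk_A$ acts locally freely, and the tangent distribution $\cV_A$ of its orbits is complementary to $\cH$. The distribution $\cV_A$ is $G$-invariant because $\bT$ is central.

Given a $G$-invariant covariant tensor $t$ on $S$, let $t^A$ be the tensor on $Z$ which agrees with $\pi^*t$ on $\cH$ and is annihilated by $\cV_A$. The map $t\mapsto t^A$ is a bijection onto the $G$-invariant tensors annihilated by $\cV_A$. These tensors are invariant under $\fk_A$, so they descend to the local leaf spaces of $\cV_A$. If $\fk_A$ is the Lie algebra of a freely acting subtorus $K'$, they are exactly the $G$-invariant tensors on $Z/K'$.

For a $G$-invariant metric $g$ on $S$, we may thus take the Ricci tensor of $g^A$ on the local leaf spaces and transfer it back to $S$. Call the result $\Ric_A(g)$. It is defined whether or not the leaves are closed.

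To express it locally, cover $S$ by finitely many open sets $U$, each with a section $\iota$ of $\pi$ defined near its closure. Let $\mathrm{pr}_A:TZ\to\cH$ be the projection along $\cV_A$, and put
\[
P_A=d\pi\circ\mathrm{pr}_A\circ d\iota\ \in\ \mathrm{End}(TU).
\]
This endomorphism depends smoothly on $A$, and $P_0=\mathrm{id}$. For small $A$ it is invertible, so $\iota$ is transverse to $\cV_A$ and provides charts for the local leaf spaces. In these charts $\iota^*t^A=P_A^*t$, where $P_A^*$ denotes the pointwise action on tensors. Hence
\begin{equation}\label{eq:local}
\Ric_A(g)=(P_A^{-1})^*\Ric(P_A^*g)\quad\text{on }U .
\end{equation}
In particular $\Ric_A(g_0)-4g_0=O(|A|)$ in every $C^l$-norm on $S$. For the circle bundles of Section~\ref{sec:main}, $|A|$ will be of order $k^{-1}$.

\begin{remark}
In \cite{Br,Fi} the inverse of the linearised operator grows with $k$, and approximate solutions of high order are needed. Here all norms are taken on $S$ and nothing degenerates, so the first order is enough.
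\end{remark}

\subsection{The linearised equation}

\begin{proposition}\label{prop:kernel}
Suppose $\cD(S)^G=0$. If a smooth $G$-invariant symmetric tensor $\dot g$ on $S$ satisfies $\Ric'_{g_0}(\dot g)=4\dot g$, then $\dot g$ is a Lie derivative of $g_0$.
\end{proposition}

The proof occupies the rest of this section. We split $\dot g$ using (F1) and (F2) and remove the parts one after another.

\subsubsection{Linearisation formulas}

A $\xi$-invariant metric on $S$ can be written uniquely as $\hat\gamma+e^{2u}\theta^2$, where $\hat\gamma$, $u$ and $\theta-\eta$ are basic. Put $F=d\theta$ and $(F\circ F)_{ab}=F_{ac}F_{bd}\hat\gamma^{cd}$. By the Kaluza--Klein formulas, the horizontal, mixed and vertical parts of the equation $\Ric=4g$ are
\begin{align}
\Ric(\hat\gamma)-\nabla^2u-du\otimes du-\tfrac12e^{2u}F\circ F&=4\hat\gamma,\label{eq:KK1}\\
d(e^{3u}*F)&=0,\label{eq:KK2}\\
\Delta u-|du|^2+\tfrac14e^{2u}\tr(F\circ F)&=4,\label{eq:KK3}
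\end{align}
where all operators are those of $\hat\gamma$. The metric $g_0$ corresponds to $(\hat\gamma,u,F)=(\gamma,0,2\omega)$, for which $F\circ F=4\gamma$.

By $(\ast)$ the tensor $\dot g$ is $\xi$-invariant. Let $(h,v,\alpha)$ be the corresponding variation of $(\hat\gamma,u,\theta)$, and put
\[
\varphi=d\alpha,\qquad \beta=\delta h+\tfrac12d\tr h+dv .
\]
The variation of $\Ric(\hat\gamma)-\nabla^2u$ is $\frac12\Delta_Lh-\delta^*\beta$. The variation of $F\circ F$ is $4\varphi^{1,1}(\cdot,J\cdot)-4h(J\cdot,J\cdot)$. Write $\varphi=p\,\omega+\varphi'+\varphi^-$ as in (F1). Then \eqref{eq:KK1} and \eqref{eq:KK3} linearise to
\begin{align}
\Delta_Lh-2\delta^*\beta-8h+4h(J\cdot,J\cdot)-4\varphi^{1,1}(\cdot,J\cdot)-8v\gamma&=0,\label{eq:L1}\\
\Delta v+8v+4p-2\tr h&=0.\label{eq:L3}
\end{align}

We may add $G$-invariant Lie derivatives of $g_0$ to $\dot g$. The Lie derivative along the horizontal field dual to a basic one-form $W$ changes $h$ by $2\delta^*W$, leaves $v$ unchanged, and changes $\beta$ by $(\Delta-12)W$. By the spectral theorem we can therefore arrange that $\Delta\beta=12\beta$.

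Write $\beta=df+\beta_1$, with $f$ of mean zero and $\beta_1$ coclosed. Both $f$ and $\beta_1$ are annihilated by $\Delta-12$. Then $2\delta\delta^*\beta_1=(\Delta-12)\beta_1=0$, so $\delta^*\beta_1=0$. The definition of $\beta$ now gives
\[
\|\beta_1\|^2_{L^2}=\langle\beta,\beta_1\rangle_{L^2}=\langle h,\delta^*\beta_1\rangle_{L^2}=0 .
\]
We may still use $W=df_1$ with $\Delta f_1=12f_1$. This leaves $\beta$ unchanged and adds $-24f_1$ to $\tr h$. All these choices can be made $G$-invariantly. So we assume from now on that
\begin{equation}\label{eq:gauge}
\beta=df,\qquad \Delta f=12f,\qquad \tr h\perp\ker(\Delta-12).
\end{equation}

\subsubsection{Removing the anti-Hermitian part}

By (F3) the tensor $\delta^*\beta=\nabla^2f$ is Hermitian. The anti-Hermitian part of \eqref{eq:L1} is therefore
\[
(\Delta_L-12)h_A=0 .
\]
By (F2), $h_A$ lies in $\cD(S)^G$, so $h_A=0$. With $\psi=h(J\cdot,\cdot)$ and $\chi$ as in (F3), equation \eqref{eq:L1} becomes
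\begin{equation}\label{eq:herm}
(\Delta-4)\psi-4\varphi^{1,1}-2\chi-8v\omega=0 .
\end{equation}

\subsubsection{Reducing the two-form part to functions}

We now linearise \eqref{eq:KK2}. The form $\omega+t\psi$ is the fundamental form of the Hermitian metric $\gamma+th$, so it is self-dual for that metric. Differentiating in $t$ shows that the variation of the Hodge star sends $\omega$ to $\psi-*\psi=2\psi^-$. Hence
\[
d(6v\omega+*\varphi+4\psi^-)=0 .
\]
Adding $d\varphi=0$, we find that
\[
\sigma:=\psi^-+\tfrac12(3v\omega+\varphi^+)
\]
is closed. Thus $(\Delta-4)\sigma-4\varphi-2\chi$ is closed as well. Its anti-self-dual part vanishes by \eqref{eq:herm}. By (F1) there is a constant $c$ such that
\begin{equation}\label{eq:sigma}
(\Delta-4)\sigma-4\varphi-2\chi=c\,\omega .
\end{equation}

The part of \eqref{eq:sigma} of type $(2,0)+(0,2)$ reads $\frac12(\Delta-12)\varphi'=0$, so $\varphi'=0$ by (F1). Thus $\varphi$ and $\sigma$ are closed $(1,1)$-forms. Define basic functions $s$ and $r$ by
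\[
\sigma^+=s\,\omega,\qquad \psi=\sigma+r\,\omega .
\]
Then
\begin{equation}\label{eq:ps}
p=2s-3v,\qquad \tr h=4(s+r).
\end{equation}

\subsubsection{Removing the function part}

We have four relations between the functions $r,s,v,f$:
\begin{align}
(\Delta-4)r&=8v-c,\label{eq:a}\\
(\Delta-4)v&=8r,\label{eq:b}\\
(\Delta-12)s+12v+6f&=c,\label{eq:c}\\
d(r+v)&=df.\label{eq:d}
\end{align}
Equation \eqref{eq:a} is the difference of \eqref{eq:herm} and \eqref{eq:sigma}. Equation \eqref{eq:b} is \eqref{eq:L3} combined with \eqref{eq:ps}. Equation \eqref{eq:c} is the $\omega$-component of \eqref{eq:sigma}, using \eqref{eq:ps} and $\chi^+=-3f\omega$. For \eqref{eq:d}, note that by (F2) the closed form $\sigma$ contributes nothing to $\delta h+\frac12d\tr h$, while $r\gamma$ contributes $-dr+2dr=dr$. So $\beta=d(r+v)$, and \eqref{eq:gauge} applies.

Subtracting \eqref{eq:b} from \eqref{eq:a} gives $(\Delta+4)(r-v)=-c$, so $r-v$ is constant. By \eqref{eq:d}, the function $v-\frac12f$ is then constant. Now \eqref{eq:c} says that $(\Delta-12)s+12f$ is constant. Integrating against $f$ gives $f=0$. Therefore $v$ and $r$ are constants.

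Equations \eqref{eq:b} and \eqref{eq:a} now give $r=-v/2$ and $c=6v$. On the other hand $p$ has mean zero, so $s$ has mean $3v/2$, and averaging \eqref{eq:c} gives $c=-6v$. Hence $v=r=c=0$.

It follows that $\Delta s=12s$ and $\tr h=4s$, so $s=0$ by \eqref{eq:gauge}. Then $p=0$, so $\varphi^+=0$, and $\varphi=0$ by (F1). The form $\sigma$ is closed and anti-self-dual, hence harmonic, and \eqref{eq:sigma} gives $\sigma=0$. Thus $h=0$, $v=0$ and $d\alpha=0$.

Finally $b_1(S)=0$ by Myers' theorem, so $\alpha=dq$ for a function $q$, which is basic because $\alpha(\xi)=0$. Then $\dot g=\eta\otimes dq+dq\otimes\eta=\mathcal L_{q\xi}\,g_0$. This proves Proposition~\ref{prop:kernel}.\qed

\section{Analytic aspects}

We now correct the approximate solution, and then deduce the theorems of Section~\ref{sec:main}. Until the proof of Theorem~\ref{thm:adiabatic} is complete we assume $(\ast)$ and $\cD(S)^G=0$. In this section $\delta$ and $\delta^*$ refer to five-dimensional metrics, and to $g_0$ if none is indicated.

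\subsection{The parametrised equation}

For a metric $g$ in dimension five, put
\[
\Ein(g)=\Ric(g)-\tfrac12\Scal(g)\,g+6g .
\]
If $E=\Ric(g)-4g$, then $\Ein(g)=E-\frac12(\tr_gE)g$. So $\Ein(g)=0$ is equivalent to $\Ric(g)=4g$, and the two linearisations at $g_0$ have the same kernel. The Bianchi identity reads $\delta_g\Ein(g)=0$.

We use the divergence gauge, as in \cite{An}. Write $C_G^{l,1/2}$ for the H\"older space of $G$-invariant symmetric two-tensors on $S$. For small $A$ and for $g$ near $g_0$ in $C_G^{2,1/2}$, define $\Phi(A,g)\in C_G^{0,1/2}$ by
\begin{equation}\label{eq:Phi}
\Phi(A,g)^A=\Ein(g^A)+\delta^*_{g^A}\big((\delta_{g_0}g)^A\big).
\end{equation}
Here the one-form $\delta_{g_0}g$ is computed on $S$, and the other operators act on the local leaf spaces of $\cV_A$. We have $\Phi(0,g_0)=0$, and the derivative with respect to $g$ at this point is the operator
\[
L=\Ein'_{g_0}+\delta^*\delta\quad\text{on }S .
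\]

\subsection{Local analysis}

\begin{lemma}\label{lem:elliptic}
The map $\Phi$ is smooth near $(0,g_0)$, and $L$ is elliptic. If $(A,g)$ is sufficiently close to $(0,g_0)$ and $\Phi(A,g)=0$, then $g$ is smooth.
\end{lemma}

\begin{proof}
As in \eqref{eq:local}, on each of the finitely many sets $U$ we have
\[
\Phi(A,g)=(P_A^{-1})^*\Big[\Ein(P_A^*g)+\delta^*_{P_A^*g}\big(P_A^*\delta_{g_0}g\big)\Big].
\]
This is a quasilinear second order differential expression in $g$ whose coefficients are smooth in all variables, including $A$. So $\Phi$ is a smooth map of H\"older spaces.

Suppose the symbol of $L$ at a unit covector $n$ annihilates a symmetric tensor $h$. By the Bianchi identity, the contraction with $n$ of the symbol of $\Ein'$ vanishes. Contracting the symbol of $L$ with $n$ therefore gives $h(n,\cdot)+h(n,n)\,n=0$, whence $h(n,\cdot)=0$. The symbol of $\Ein'$ then annihilates $h$, and so does that of $\Ric'$. This means $h+(\tr h)\,n\otimes n=0$. Taking the trace gives $\tr h=0$, so $h=0$.

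Ellipticity is an open condition. Hence near $(0,g_0)$ the equation $\Phi(A,g)=0$ is an elliptic system for $g$ on each $U$, and its $C^{2,1/2}$ solutions are smooth by elliptic regularity.
\end{proof}

\subsection{Global analysis}

\begin{lemma}\label{lem:iso}
The operator $L:C^{2,1/2}_G\to C^{0,1/2}_G$ is an isomorphism.
\end{lemma}

\begin{proof}
Up to sign, $\Ein'_{g_0}$ is the Hessian of $g\mapsto\int_S(\Scal(g)-12)\,d\!\vol_g$ at a critical point. So $L$ is formally self-adjoint. It is also elliptic and commutes with $G$, so it suffices to show that it has no $G$-invariant kernel.

Let $Lh=0$ with $h$ invariant; then $h$ is smooth. The linearised Bianchi identity $\delta\Ein'_{g_0}=0$ gives $\delta\delta^*\delta h=0$. Pairing with $\delta h$ gives $\delta^*\delta h=0$, and pairing this with $h$ gives $\delta h=0$. Hence $\Ein'_{g_0}(h)=0$. By Proposition~\ref{prop:kernel}, $h=\delta^*W$ for some one-form $W$. Then $\|h\|^2_{L^2}=\langle\delta h,W\rangle_{L^2}=0$.
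\end{proof}

\subsection{Applying the implicit function theorem}

\begin{proof}[Proof of Theorem~\ref{thm:adiabatic}]
By Lemmas~\ref{lem:elliptic} and~\ref{lem:iso} and the implicit function theorem, for every small $A$ there is a smooth $G$-invariant metric $g(A)$ on $S$ with
\[
\Phi(A,g(A))=0,\qquad \|g(A)-g_0\|_{C^{2,1/2}}=O(|A|).
\]
Let $\mathcal U$ consist of the $\fk_A$ with $A$ in a small ball.

Suppose that $\fk_A\in\mathcal U$ is the Lie algebra of a freely acting subtorus $K'$. Then $g(A)^A$ and $(\delta_{g_0}g(A))^A$ descend to a smooth metric $g'$ and a smooth one-form $W$ on the closed manifold $Z/K'$. By \eqref{eq:Phi},
\[
\Ein(g')+\delta^*_{g'}W=0 .
\]
By the Bianchi identity the two terms are $L^2$-orthogonal on $Z/K'$. So both vanish, and $\Ric(g')=4g'$.

Every $\bT$-orbit in $Z$ meets one of the slices $\iota(U)$, and on such a slice $g'$ is represented by $P_A^*g(A)$. These local metrics are uniformly $C^2$-close to $g_0$, which bounds the curvature of $g'$.

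For the volume, fix an inner product on $\ft$. Give $Z$ the metric for which $\cH\perp\cV_A$, which equals $g(A)$ on $\cH$, and which is induced from $\fk_A\subset\ft$ on $\cV_A$. Its volume is bounded independently of $A$. The projection $Z\to Z/K'$ is a Riemannian submersion whose fibres are isometric to $K'$. Hence $\vol(g')\leq\mathrm{const}/\vol(K')$. The subtorus $K'$ is determined by the exterior product of a basis of its lattice. This product has length $\vol(K')$ and lies in a fixed exterior power of the lattice of $\bT$. So only finitely many $K'$ have volume below any given bound, and the last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b=b_2(M)$. If $b=0$, then $M=S^5$ and we take the round metric. Otherwise take a toric Sasaki--Einstein structure on $S=\#\,b\,(S^2\times S^3)$. Write $S=Z/K_\nu$, with $Z$ as in \eqref{eq:Z} and $N=b+3$. Then $(\ast)$ holds with $G=\bT=T^N$, and $\cD(S)^G=0$ by Lemma~\ref{lem:toric}.

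Let $\mathcal U$ be given by Theorem~\ref{thm:adiabatic}. By Lemma~\ref{lem:dense} there are infinitely many distinct tori $K_w$, with Lie algebra in $\mathcal U$, such that $M_w$ is spin if $M$ is spin and non-spin if $M$ is not. By Lemma~\ref{lem:top} and the Smale--Barden classification, each of these $M_w$ is diffeomorphic to $M$. Theorem~\ref{thm:adiabatic} provides the required metrics, and they are invariant under the three-tori $T^N/K_w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:further}]
(i) The surface $X$ is K\"ahler--Einstein \cite{TY}, and $H^1(X,T_X)=0$ because its degree is at least five. The circle bundle $S$ of $K_X^{-1}$ is therefore Sasaki--Einstein, with $\cD(S)=0$. Let $Z$ be the fibre product over $X$ of $S$ and the circle bundle with Euler class $e$. Then $(\ast)$ holds with $G=\bT=S^1\times S^1$ and $K=\{1\}\times S^1$. The circles
\[
K_k=\{(z,z^{-k}):\ z\in S^1\}
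\]
act freely, and their Lie algebras converge to $\fk$. The quotient $Z/K_k$ is the circle bundle with Euler class $e+k\,c_1(X)$. Now apply Theorem~\ref{thm:adiabatic}.

(ii) Let $\cX$ be the K\"ahler--Einstein orbifold of Section~\ref{sec:torsion}. Let $H$ be the pull-back of $\mathcal O_{\bP^2}(1)$, and let $E_1,\dots,E_b$ be the exceptional curves. The isotropy groups of $\cX$ act faithfully on $K_\cX^{-1}=\mathcal O(C/m)$. So the circle bundle $S$ of $K_\cX^{-1}$ is a smooth Sasaki--Einstein manifold.

Let $Z$ be the fibre product of $S$ with the circle bundle of $H$. The automorphism $\tau$ lifts to both line bundles, so $(\ast)$ holds with $\bT=S^1\times S^1$, $G=\bT\times\langle\tau\rangle$ and $K=\{1\}\times S^1$. By Lemma~\ref{lem:cubic}, $\cD(S)^G=0$. The only non-trivial isotropy group of $\bT$ on $Z$ is $\bZ/m\times\{1\}$, so $K_k$ acts freely when $k$ is prime to $m$. For large such $k$, Theorem~\ref{thm:adiabatic} gives an Einstein metric on $M=Z/K_k$. This manifold is the circle bundle over $\cX$ with Euler class $e_k=H+k\,C/m$.

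It remains to identify $M$. The complement of a smooth plane cubic has cyclic fundamental group generated by a meridian, and it is a Zariski open subset of $X\setminus C$. The meridian is null-homotopic in $X\setminus C$, because the sphere $E_1$ meets $C$ transversally in one point. Hence $\cX$ has trivial orbifold fundamental group.

Since $C=3H-\sum_iE_i$, the group $H^2_{\mathrm{orb}}(\cX;\bZ)=\Pic(\cX)$ is free with basis $C/m,H,E_2,\dots,E_b$. Thus $e_k$ is primitive. By the homotopy and Gysin sequences, $M$ is simply connected, and $H^2(M;\bZ)=\Pic(\cX)/\bZ e_k$ is free with basis $C/m,E_2,\dots,E_b$. In particular $b_2(M)=b$.

The bundle $TM$ is the sum of a trivial line and the pull-back of $T_\cX$. So $w_2(M)$ is the reduction modulo $2$ of the basis element $c_1(\cX)=C/m$, and it is non-zero.

Finally we use Koll\'ar's computation \cite[Theorem~5.7]{Ko1}. For a simply connected smooth Seifert circle bundle over a projective orbifold surface, with branch curves of genera $\mathsf g_i$ and multiplicities $m_i$, the torsion subgroup of $H_2$ is $\bigoplus_i(\bZ/m_i)^{2\mathsf g_i}$. Here there is a single branch curve, of genus one and multiplicity $m$. Hence $H_2(M;\bZ)\cong\bZ^b\oplus(\bZ/m)^2$.
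\end{proof}

\end{document}
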